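\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\db}{\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\mm}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Stable embeddings of compact strictly pseudoconvex CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact embeddable strictly pseudoconvex CR manifold has an embedding that is stable under all embeddable deformations. In dimension three, every embedding is stable if and only if the Stein filling has only rational singularities; this contains a conjecture of Lempert. In the presence of a circle action, embeddings of high weight are stable under deformations that need not be invariant, with an explicit and sharp threshold.
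\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Throughout, $(X,J)$ is a compact connected strictly pseudoconvex CR manifold of dimension $2n-1\geq3$. It embeds in some $\C^N$ if $n\geq3$ \cite{BdM}. If $n=2$ it may fail to embed \cite{BE}, although it does embed when it carries a transversal CR $S^1$-action \cite{Ep92,Le92}.

Assume that $J$ is embeddable. We call a smooth CR function $f$ \emph{stable} if, for every sequence of embeddable CR structures $J_\nu\to J$, there are $J_\nu$-CR functions $f_\nu\to f$. Both limits are in the $C^\infty$ topology, and the contact distribution may vary. A CR embedding is stable if its components are. In that case every embeddable structure near $J$ is induced by a nearby embedding into the same space.

For $n\geq3$, Tanaka \cite{Ta} proved stability in families along which the first Kohn--Rossi cohomology has constant dimension; see also Huang, Luk and Yau \cite{HLY}. For $n=2$, Catlin and Lempert \cite{CL} found unstable embeddings. Lempert \cite{Le94} proved that embeddings into $\C^2$ are stable. He conjectured that every embedding is stable when $X$ bounds a Stein manifold (see \cite[Section 1]{LS}). Epstein and Henkin \cite{EH} obtained stability results for certain boundaries of pseudoconcave surfaces, and Li and Su \cite{LS} treated boundaries of holomorphic families of Stein surfaces. Epstein \cite{Ep12} bounded the relative index of embeddable deformations and deduced that they form a closed set.

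Our starting point is the theorem of Hsiao, Li and Marinescu \cite{HLM}. It says that, given a transversal CR $S^1$-action and an \emph{invariant} deformation with fixed contact distribution, all equivariant embeddings of sufficiently high weight are stable along that deformation. We remove the restrictions on the deformation, and also the circle action itself.

Let $V$ be the normal Stein space bounded by $X$, and let $\pi:Y\to\ol V$ be a resolution. CR functions extend holomorphically to $V$. For $p\in V$ let $\mm_p$ be the maximal ideal of $\cO_{V,p}$, and put
\[
h_p=\dim(R^1\pi_*\cO_Y)_p,\qquad h(X)=\sum_ph_p=\dim H^{0,1}(Y).
\]
Thus $h_p=0$ at smooth points. For $n=2$, $h_p$ is the geometric genus, which vanishes exactly when $p$ is smooth or a rational singularity.

\begin{theorem}\label{main}
Let $X$ be embeddable. A CR function $f$ is stable provided that
\[
f-f(p)\in\mm_p^{2h_p}\quad\text{for every $p\in V$ with $h_p>0$.}
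\]
Moreover, every sequence of embeddable structures $J_\nu\to J$ has a subsequence along which the limits of $J_\nu$-CR functions form a subalgebra of codimension at most $h(X)$ in the algebra of CR functions.
\end{theorem}

\begin{corollary}\label{exists}
Every embeddable $X$ admits a stable CR embedding.
\end{corollary}

\begin{theorem}\label{three}
Let $X$ be embeddable and three-dimensional. Every CR embedding of $X$ is stable if and only if $V$ has at most rational singularities. In particular, Lempert's conjecture holds.
\end{theorem}

Suppose now that $X$ has a transversal CR $S^1$-action. Let $H^0_{b,m}(X)$ be the space of CR functions of weight $m$, that is, with $f(e^{i\theta}x)=e^{im\theta}f(x)$. If $h(X)=0$, put $m_0=0$. Otherwise $V$ has exactly one singular point $o$, and we put
\[
m_0=(2h(X)-1)\,w,
\]
where $w$ is the largest absolute value of a weight on $\mm_o/\mm_o^2$.

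\begin{theorem}\label{circle}
Every CR embedding whose components lie in spaces $H^0_{b,m_j}(X)$ with $m_j>m_0$ is stable under all embeddable deformations. For invariant deformations, the nearby embeddings can be chosen equivariant.
\end{theorem}

\begin{theorem}\label{sharp}
For all $n\geq2$ and $g\geq1$ there is an $X$ of dimension $2n-1$ with a free transversal CR $S^1$-action, $h(X)=g$ and $w=1$, which carries an unstable CR function in $H^0_{b,2g-1}(X)\cap\mm_o^{2g-1}$.
\end{theorem}

Hence the exponent $2h_p$ is optimal in every dimension and for every value of $h_p$, and $m_0$ cannot be lowered in general. We do not determine all the stable functions on an individual $X$ with $h(X)>0$.

Section~\ref{s:pre} collects the tools, of which the deepest is Epstein's index formula. In Section~\ref{s:fin} we show that a deformation destroys only finitely many dimensions of CR functions. The surviving functions are used in Section~\ref{s:fill} to prove that the fillings converge outside a finite set. In Section~\ref{s:loc} a uniform estimate for $\db$ localizes the problem at that set and gives Theorem~\ref{main}. The remaining theorems are proved in Section~\ref{s:app}.

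\section{Preliminaries}\label{s:pre}

\subsection{Limit algebras}
Write $\cO$ and $\cO_\nu$ for the algebras of smooth CR functions of $J$ and $J_\nu$. Let $\operatorname{dist}$ be a bounded metric defining the topology of $C^\infty(X)$. The functions $\operatorname{dist}(\cdot,\cO_\nu)$ are $1$-Lipschitz on a separable space, so they converge pointwise along a subsequence. When they converge, and the $J_\nu\to J$ are embeddable, we call
\[
A=\{f:\operatorname{dist}(f,\cO_\nu)\to0\}
\]
the \emph{limit algebra} of the sequence. It is a closed unital subalgebra of $\cO$, and it does not change on passing to a subsequence. A function is stable if and only if it lies in every limit algebra.

\subsection{Stein fillings}
We use two standard facts.

(F1) If $X$ is embeddable, it bounds a strictly pseudoconvex domain $V=\{\rho<0\}$, with $\rho$ plurisubharmonic, in a normal Stein space $V^+$. The singular set of $V^+$ is finite and misses $X$ \cite{HL,Le95}. CR functions extend to holomorphic functions on $V$, smooth up to $X$. Hence the filling $\ol V$ is unique, and CR diffeomorphisms extend to biholomorphisms of fillings. Conversely, the boundary of a relatively compact strictly pseudoconvex domain in a complex manifold is embeddable.

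(F2) A compact connected strictly pseudoconvex hypersurface in the regular part of $\ol V$ bounds a domain in $V$ on its pseudoconvex side, and this domain is its filling. Indeed $H_{2n-1}(V^+,\mathbb Z)=0$, and the maximum principle applies to $\rho$.

We write $V_\nu$ for the filling of $J_\nu$, and $I,I_\nu$ for complex structures on fillings.

\begin{lemma}\label{conv}
\textup{(a)} Let $I_\nu\to I$ be complex structures converging in $C^\infty_{loc}$ on a connected manifold with nonempty boundary. Let $u_\nu$ be uniformly bounded $I_\nu$-holomorphic functions, smooth up to the boundary. If their boundary values converge in $C^\infty_{loc}$, then $u_\nu$ converges in $C^\infty_{loc}$, up to the boundary, to an $I$-holomorphic function.

\textup{(b)} Let $u_\nu\to u$ and $v_\nu\to v\not\equiv0$ be $I_\nu$-holomorphic functions on a connected open manifold, where $I_\nu\to I$. If $u_\nu/v_\nu$ is holomorphic, then it converges, and $u/v$ is holomorphic.

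\textup{(c)} Let $z_\nu\to z$ be CR maps $X\to\C^n$ and let $a_\nu\to a$ be CR functions, all extended to the fillings. Then the traces $\operatorname{Tr}a_\nu(\zeta)=\sum_{z_\nu(y)=\zeta}a_\nu(y)$, counted with multiplicity, converge to $\operatorname{Tr}a$ locally uniformly on $\C^n\setminus z(X)$.
\end{lemma}

\begin{proof}
(a) The $u_\nu$ satisfy the elliptic equations $\operatorname{tr}\partial\db u_\nu=0$, whose coefficients converge. Schauder estimates give compactness, and a holomorphic limit is determined by its boundary values.

(b) Choose $I_\nu$-holomorphic charts that converge, and apply Cauchy's formula on circles where $v\neq0$.

(c) These fibres are compact analytic subsets of a Stein space, hence finite. By Stokes' theorem, $\operatorname{Tr}a_\nu(\zeta)=\int_Xa_\nu\,z_\nu^*k_\zeta$, where $k_\zeta$ is the Bochner--Martinelli form with pole $\zeta$.
\end{proof}

\subsection{The relative index}
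Let $\chi$ and $\sigma$ denote the Euler characteristic and the signature.

\begin{theorem}[Epstein \cite{Ep08,Ep12}]\label{epstein}
Let $J_0,J_1$ be CR structures on a compact $3$-manifold $X$, with the same co-oriented contact structure. Suppose that they bound resolutions $Y_0,Y_1$ of normal Stein fillings, and let $S_0,S_1$ be their Szeg\H o projectors. Then $S_1:\operatorname{Im}S_0\to\operatorname{Im}S_1$ is Fredholm, of index
\[
\dim H^{0,1}(Y_0)-\dim H^{0,1}(Y_1)+\tfrac14\big((\chi+\sigma)(Y_0)-(\chi+\sigma)(Y_1)\big).
\]
Moreover $(\chi+\sigma)(Y_1)\geq1-b_1(X)$.
\end{theorem}

\section{The codimension of a limit algebra}\label{s:fin}

Fix a proper holomorphic embedding $\Phi=(\Phi_j)$ of $V^+$ into a complex Euclidean space. For $p\in V$ and small $r>0$, put $D_p(r)=\{|\Phi-\Phi(p)|<r\}$. Its boundary $X_p(r)$, the link of $p$, is connected and strictly pseudoconvex.

\begin{proposition}\label{finite}
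Every limit algebra has finite codimension in $\cO$. On a link $X_p(r)$ the codimension is at most $h_p$. On the boundary of a strictly convex domain in $\C^n$ it is zero.
\end{proposition}

The last assertion is due to Tanaka and Lempert. The argument for $n=2$ combines the perturbation method of \cite{BE} with Theorem~\ref{epstein}.

\begin{proof}
Put
\[
k=h(X)\quad(n\geq3),\qquad k=h(X)+\tfrac14\big((\chi+\sigma)(Y)+b_1(X)-1\big)\quad(n=2).
\]
For a convex boundary, $k=0$. For a link with $n=2$, the surface $Y$ retracts onto the exceptional set and has negative definite intersection form. Then $b_2(Y)+\sigma(Y)=0$ and $b_1(Y)=b_1(X)$, so $k=h_p$. It therefore suffices to show that each subspace $E\subset\cO$ of finite dimension greater than $k$ contains a nonzero element of $A$. By Gray's theorem we may assume that the contact distribution is fixed. Write $\db_\nu$ for the tangential Cauchy--Riemann operator of $J_\nu$.

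\emph{Case $n\geq3$.} The Kohn Laplacian $\Box$ on $(0,1)$-forms has a kernel of dimension $h(X)$ \cite{Ya}. Identify the bundles of $(0,1)$-forms so that the coefficients of $\Box_\nu$ converge to those of $\Box$. Kohn's estimates
\[
\|\beta\|_{s+1}\leq C_s(\|\Box_\nu\beta\|_s+\|\beta\|_0)
\]
then hold uniformly in $\nu$ \cite{FK}. Let $c>0$ be smaller than the first positive eigenvalue of $\Box$, and let $\Pi_\nu$ be the spectral projection of $\Box_\nu$ for $[0,c]$. Orthonormal eigenforms in its range subconverge smoothly to harmonic forms, so $\operatorname{rank}\Pi_\nu\leq k$ for large $\nu$.

Choose unit vectors $f_\nu\in E$ with $\Pi_\nu\db_\nu f_\nu=0$. We may assume $f_\nu\to f\neq0$. Then $\db_\nu f_\nu\to0$ smoothly, and so does $\beta_\nu=\Box_\nu^{-1}\db_\nu f_\nu$. The form $\db_\nu^*\db_\nu\beta_\nu=\db_\nu(f_\nu-\db_\nu^*\beta_\nu)$ lies in the ranges of both $\db_\nu^*$ and $\db_\nu$, so it vanishes. Thus $f_\nu-\db_\nu^*\beta_\nu\in\cO_\nu$, and $f\in A$.

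\emph{Case $n=2$.} Write $\db_\nu=\db_b+\mu_\nu\partial_b$, where $\mu_\nu\to0$ smoothly. Let $S,S_\nu$ be the Szeg\H o projectors for a fixed volume form, and let $\Gamma^s$ be the Folland--Stein spaces, with $\Gamma^0=L^2$. By embeddability, $S$ and $S_\nu$ are Heisenberg operators of order $0$, and there is an operator $G$ of order $-1$ with $G\db_b=1-S$ \cite[\S25]{BG}. Hence $R_\nu=G\mu_\nu\partial_b$ tends to $0$ in operator norm on each $\Gamma^s$, $s\geq0$, and
\[
Su=(1+R_\nu)u\qquad\text{for }u\in\operatorname{Im}S_\nu.
\]
So $S:\operatorname{Im}S_\nu\to\operatorname{Im}S$ is injective for large $\nu$. Its adjoint is the restriction of $S_\nu$. By Theorem~\ref{epstein} its range has codimension at most $k$.

Choose unit vectors $f_\nu\in E$ in that range, with $f_\nu\to f\neq0$. Then $(1+R_\nu)^{-1}f_\nu$ lies in $\operatorname{Im}S_\nu$ and tends to $f$ in every $\Gamma^s$. Since $S_\nu$ is bounded on $\Gamma^s$ and preserves $C^\infty$, the space $\cO_\nu$ is dense in $\operatorname{Im}S_\nu\cap\Gamma^s$. A diagonal argument gives $f\in A$.
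\end{proof}

\begin{lemma}\label{rank}
Let $A$ be a subalgebra of codimension $k$ in a commutative unital $\C$-algebra $R$, and let $\lambda$ be a linear functional vanishing on $A$. Then the ideal $\mathfrak a_\lambda=\{f:\lambda(fR)=0\}$ has codimension at most $2k$.
\end{lemma}

\begin{proof}
If $e_1,\dots,e_k$ span a complement of $A$, then $\mathfrak a_\lambda$ contains every $f\in A$ with $\lambda(fe_1)=\dots=\lambda(fe_k)=0$.
\end{proof}

\section{Stability of the Stein filling}\label{s:fill}

Fix a sequence $J_\nu\to J$ with limit algebra $A$. Intersecting the ideals $\mathfrak a_\lambda$ over a basis of the annihilator of $A$, we obtain an ideal of $\cO$ that has finite codimension and lies in $A$. So there are nonzero polynomials $q_j$ such that
\begin{equation}\label{gj}
g_j\cO\subset A,\qquad\text{where }g_j=q_j(\Phi_j).
\end{equation}
The common zero set $Q$ of the $g_j$ in $\ol V$ is finite. Multiplying the $q_j$ by further factors, we may assume that $Q$ is nonempty and contains the singular points. Put
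\[
P=Q\cap V,\qquad F=(g_j,\ g_j\Phi_k)_{j,k}:\ol V\to\C^N.
\]
Then $F^{-1}(0)=Q$, and $F$ is an injective immersion on $\ol V\setminus Q$. By \eqref{gj} there are $J_\nu$-CR maps $F_\nu\to F$ on $X$. Their extensions to $\ol V_\nu$ are uniformly bounded.

A \emph{sheet} over an open set $U\subset\ol V$ is a sequence of smooth open embeddings $s_\nu:U\to\ol V_\nu$, defined for large $\nu$, such that
\[
s_\nu=\id\text{ on }U\cap X,\qquad s_\nu^*I_\nu\to I,\qquad F_\nu\circ s_\nu\to F\quad\text{in }C^\infty_{loc}(U).
\]

\begin{proposition}\label{fill}
There are open embeddings $\iota_\nu$ into $\ol V_\nu$, defined on open sets exhausting $\ol V\setminus P$, which form a sheet over every relatively compact open subset of $\ol V\setminus P$.
\end{proposition}

\begin{proof}
In Steps 1 and 2 we prove the following for each $x\in\ol V\setminus Q$.
\begin{itemize}
\item[$(*)$] There are a sheet $s_\nu$ over a neighbourhood $U$ of $x$, and a neighbourhood $W$ of $F(x)$, with $F_\nu^{-1}(W)\subset s_\nu(U)$ for large $\nu$.
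\end{itemize}

\emph{Step 1: interior points.} Let $\xi\in\C^N\setminus(F(X)\cup\{0\})$. For a linear map $\ell:\C^N\to\C^n$ put $z=\ell\circ F$ and $z_\nu=\ell\circ F_\nu$. Since $\dim X<2n$, Sard's theorem shows that for generic $\ell$ the point $\ell(\xi)$ is a regular value of $z$ lying outside $z(X\cup Q)$. Over a small ball $B$ about $\ell(\xi)$, the map $z$ is a covering with sections $\sigma_1,\dots,\sigma_d$, where $d\geq0$. Shrinking $B$, choose a linear form $b$ such that the functions $b\circ F\circ\sigma_i$ take distinct values at each point of $\ol B$.

Apply Lemma~\ref{conv}(c) to the powers of $b\circ F_\nu$. It shows that $z_\nu$ has degree $d$ over $B$, and that the values of $b\circ F_\nu$ on its fibres converge uniformly to those of $b\circ F$. These values are therefore distinct, so $z_\nu^{-1}(B)$ is the union of $d$ disjoint holomorphic sections $\sigma_{\nu,i}$. The traces of $F_\nu\cdot(b\circ F_\nu)^k$ also converge. Solving a Vandermonde system gives $F_\nu\circ\sigma_{\nu,i}\to F\circ\sigma_i$.

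If $\xi=F(x)$, exactly one $\sigma_i$ passes through $x$, and $s_\nu=\sigma_{\nu,i}\circ z$ satisfies $(*)$. If $\xi\notin F(\ol V)$, then $F_\nu(\ol V_\nu)$ eventually misses a neighbourhood of $\xi$. Consequently,
\begin{equation}\label{near}
\text{every neighbourhood of $F(\ol V)$ contains $F_\nu(\ol V_\nu)$ for large $\nu$.}
\end{equation}

\emph{Step 2: points of $X\setminus Q$.} Choose a polynomial map $\ell$ such that $z=\ell\circ F$ is a coordinate system centred at $x$ in which $\ol V$ is strictly convex, with $\re z_n<0$ on $\ol V\setminus\{x\}$ near $x$. Put $z_\nu=\ell\circ F_\nu$. Take a small ball $B$ about $F(x)$, so that $F^{-1}(\ol B)$ lies in the coordinate patch. Take a small $c>0$ with $\re\ell_n<-2c$ on $F(\ol V)\cap\partial B$. By \eqref{near}, $\re z_{\nu,n}<-c$ on $F_\nu^{-1}(\partial B)$ for large $\nu$.

Near $x$, the hypersurface $z_\nu(X)$ is strictly convex. Let $C_\nu$ be the cap that it cuts out of $\{\re\zeta_n>-c\}$, including the curved boundary. Apply Lewy's extension theorem to $z_\nu^{-1}$ followed by an embedding of $V_\nu^+$. This extends $z_\nu^{-1}$ to a holomorphic map $\sigma_\nu:C_\nu\to V_\nu^+$, smooth up to the curved boundary, with $z_\nu\circ\sigma_\nu=\id$. By the maximum principle on the slices $\zeta_n=\mathrm{const}$, it takes values in $\ol V_\nu$. As $V_\nu$ is normal of dimension $n$, it is an open embedding.

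The image $\sigma_\nu(C_\nu)$ is open and closed in
\[
Z_\nu=\{F_\nu\in B,\ \re z_{\nu,n}>-c\}
\]
and contains $Z_\nu\cap X$. Any other component of $Z_\nu$ would be relatively compact in $V_\nu$, with $\re z_{\nu,n}=-c$ on its boundary. This contradicts the maximum principle, so $\sigma_\nu(C_\nu)=Z_\nu$. Near $x$, extend $z_\nu|_X$ to diffeomorphisms $\kappa_\nu$ tending to $z$. By Lemma~\ref{conv}(a), $s_\nu=\sigma_\nu\circ\kappa_\nu$ is a sheet. It satisfies $(*)$.

\emph{Step 3: gluing.} Let $s_\nu,s_\nu'$ be sheets over $U,U'$. Compare both with the sheets in $(*)$, using that $F$ is an embedding off $Q$. We find that $s_\nu^{-1}\circ s_\nu'$ is eventually defined on each compact subset of $(U\cap U')\setminus Q$ and tends smoothly to the identity there. If $U$ is a coordinate ball or half-ball and $\eta\in C_c^\infty(U)$ is a cutoff, then
\[
s_\nu\circ\big(\eta\,\id+(1-\eta)\,s_\nu^{-1}\circ s_\nu'\big)
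\]
interpolates between the two sheets on slightly smaller sets. It is still the identity on $X$.

By induction over a finite cover, we obtain local diffeomorphisms near any compact set $K\subset\ol V\setminus Q$ with the convergence properties of a sheet. They are injective on a fixed neighbourhood of each point, and their compositions with $F_\nu$ converge to the injective map $F$. Hence they are injective near $K$ for large $\nu$, and form a sheet.

\emph{Step 4: points of $Q\cap X$.} For each such point $q$, choose a small smoothly bounded domain $\Omega\subset V$ that is strictly convex in local coordinates $z$. We require that $\ol\Omega\cap Q=\{q\}$, that $\partial\Omega$ contain a neighbourhood of $q$ in $X$, and that the different $\ol\Omega$ be disjoint. Step 3 gives one sheet near the closures of all the sets $\partial\Omega\setminus X$. Extending it by the identity, we get embeddings $e_\nu:\partial\Omega\to\ol V_\nu$, with disjoint images for different $q$.

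The CR structures induced on $\partial\Omega$ are embeddable and converge to the original one. By Proposition~\ref{finite}, they admit CR maps $G_\nu\to z$. By (F1) and (F2), $e_\nu\circ G_\nu^{-1}$ extends to a biholomorphism from the closed domain bounded by $G_\nu(\partial\Omega)$ onto the closed domain $\ol\Omega_\nu\subset\ol V_\nu$ bounded by $e_\nu(\partial\Omega)$. Compose it with diffeomorphisms of $\ol\Omega$ that extend $G_\nu$ and tend to $z$. By Lemma~\ref{conv}(a), this gives a sheet near $q$.

The different $\ol\Omega_\nu$ are disjoint, because their boundaries are connected, are disjoint, and meet $X$. Step 3 therefore applies to every compact subset of $\ol V\setminus P$, using a cover in which no point of $Q$ lies in an overlap. A diagonal argument finishes the proof.
\end{proof}

\section{Localization at the singular points}\label{s:loc}

Fix $\varepsilon>0$ so small that the sets $\ol{D_p(\varepsilon)}$, $p\in P$, are disjoint neighbourhoods as in Section~\ref{s:fin}, each meeting $Q$ only in $p$. We also require that $q_j(t)\neq0$ for $0<|t-\Phi_j(p)|\leq\varepsilon$. Write $D_p=D_p(\varepsilon)$ and $X_p=X_p(\varepsilon)$.

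For fixed $r\leq\varepsilon$ and large $\nu$, let $D_{\nu,p}(r)\subset V_\nu$ be the domain bounded by $\iota_\nu(X_p(r))$. Then
\begin{equation}\label{dec}
\ol V_\nu=\iota_\nu\Big(\ol V\setminus\bigcup_{p\in P}D_p(r)\Big)\ \sqcup\ \bigsqcup_{p\in P}D_{\nu,p}(r).
\end{equation}
Indeed, the first set is connected and lies on the pseudoconcave side of each $\iota_\nu(X_p(r))$. So the union is disjoint, and it is open and closed. We use $\iota_\nu$ tacitly to compare objects on $\ol V_\nu$ and $\ol V$.

We have no control of the geometry inside $D_{\nu,p}(r)$. To solve $\db$ there we need a semipositive metric on the anticanonical bundle $K^{-1}$. It is supplied by the classical adjoint construction.

\begin{lemma}\label{tau}
For sufficiently small $r<\varepsilon/4$ and each $p\in P$, there are holomorphic sections $\tau_{\nu,1},\dots,\tau_{\nu,k}$ of $K^{-1}$ on the regular part of $D_{\nu,p}(2r)$ with the following properties. They are meromorphic on any resolution, and they converge near $X_p(r)$ to sections with no common zero on $X_p(r)$.
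\end{lemma}

\begin{proof}
A generic linear map $\ell_0:\C^N\to\C^n$ satisfies $0\notin\ell_0F(X_p)$. Choose a ball $B$ about $0$, and then $r$, such that for all $\ell$ near $\ell_0$,
\[
\ell F(X_p)\cap\ol B=\emptyset,\qquad\ell F(\ol{D_p(2r)})\subset B.
\]
Given $x\in X_p(r)$, choose such an $\ell$ for which $z(x)$ is a nonzero regular value of $z=\ell\circ F$ on $D_p\setminus\{p\}$. Choose a linear form $b$ such that $b\circ F$ separates the points of the fibre through $x$.

The map $z_\nu=\ell\circ F_\nu$ on $D_{\nu,p}(\varepsilon)$ is finite over $B$. By the maximum principle it sends $D_{\nu,p}(2r)$ into $B$. Put
\[
H_\nu(\zeta,T)=\prod_{z_\nu(y)=\zeta}\big(T-bF_\nu(y)\big),\qquad
\tau_\nu=\frac{(\partial_TH_\nu)(z_\nu,bF_\nu)}{dz_{\nu,1}\wedge\dots\wedge dz_{\nu,n}},
\]
with the product taken in $D_{\nu,p}(\varepsilon)$ and with multiplicity. At a general point of a ramification divisor, $z_\nu$ has the form $(t_1^e,t_2,\dots,t_n)$. There the denominator vanishes to order $e-1$, and the numerator contains $e-1$ factors vanishing on $t_1=0$. Hence $\tau_\nu$ is holomorphic on the regular part.

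The polynomials $H_\nu$ converge by Lemma~\ref{conv}(c). So $\tau_\nu$ converges near $X_p(r)$ by Lemma~\ref{conv}(b), and the limit is nonzero at $x$. Finitely many choices of $x$ suffice.
\end{proof}

\begin{proposition}\label{solve}
Let $\alpha_\nu$ be smooth $\db$-closed $(0,1)$-forms on $\ol V_\nu$ that vanish on each $D_{\nu,p}(\varepsilon/2)$ and tend smoothly to $0$. Then there are smooth functions $v_\nu$ on a neighbourhood of $X$ in $\ol V_\nu$ with $\db v_\nu=\alpha_\nu$ and $v_\nu|_X\to0$ in $C^\infty(X)$.
\end{proposition}

\begin{proof}
Take $r$ as in Lemma~\ref{tau} and put $M=\ol V\setminus\bigcup D_p(r)$. The common zeros of the $\tau_{\nu,j}$ in $D_{\nu,p}(r)$ stay away from the boundary. As $V_\nu$ is Stein, they are finite in number. Choose a resolution $Y_\nu\to\ol V_\nu$, obtained by blowing up over finitely many points of $\bigcup D_{\nu,p}(r)$, on which the maps $[\tau_{\nu,1}:\dots:\tau_{\nu,k}]$ are holomorphic.

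On $Y_\nu$ the $\tau_{\nu,j}$ generate, over each $D_{\nu,p}(r)$, a line bundle that agrees with $K^{-1}$ off the exceptional set. Extend it by $K^{-1}$ to a line bundle $L_\nu$ on $Y_\nu$. The metric $|s|^2/\sum_j|\tau_{\nu,j}|^2$ on $L_\nu$ is smooth and semipositively curved up to and slightly beyond $X_p(r)$. Using a fixed cutoff just outside the $X_p(r)$, extend it to a metric on $L_\nu$ that converges smoothly on $M$.

Let $\psi$ be a small multiple of $|\Phi|^2$, cut off near $Q\cap X$, such that $|F|^2+\psi$ is strictly plurisubharmonic on $M$. Then $\varphi_\nu=|F_\nu|^2+\psi$ is plurisubharmonic on $Y_\nu$, and $i\partial\db\varphi_\nu$ converges on $M$ to a positive form. Multiply the metric of $L_\nu$ by $e^{-C\varphi_\nu}$, with $C$ large and fixed. Its curvature is now at least $i\partial\db\varphi_\nu$ on all of $Y_\nu$.

Let $\omega_\nu'$ be any K\"ahler form on $Y_\nu$, and give $Y_\nu$ the metric $\omega_\nu=i\partial\db\varphi_\nu+\delta_\nu\omega'_\nu$. Choose $\delta_\nu>0$ so small that, on $M$, $\omega_\nu$ converges smoothly and $\omega_\nu\leq2i\partial\db\varphi_\nu$. For $L_\nu$-valued $(n,1)$-forms $\beta$ in the domains of $\db$ and $\db^*$, the Bochner--Kodaira--Morrey inequality gives
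\begin{equation}\label{bk}
\|\db\beta\|^2+\|\db^*\beta\|^2\geq\tfrac12\|\beta\|^2_{L^2(M)}.
\end{equation}
Harmonic forms thus vanish on $M$, and hence everywhere by unique continuation.

The bundle $K\otimes L_\nu$ is canonically trivial off the exceptional set, so $\alpha_\nu$ is a closed $L_\nu$-valued $(n,1)$-form supported in $M$. By Kohn's theorem \cite{FK}, the $\db$-Neumann problem $\Box\beta_\nu=\alpha_\nu$ has a smooth solution, and $v_\nu=\db^*\beta_\nu$ satisfies $\db v_\nu=\alpha_\nu$. From \eqref{bk},
\[
\tfrac12\|\beta_\nu\|_{L^2(M)}^2\leq(\alpha_\nu,\beta_\nu)\leq\|\alpha_\nu\|\,\|\beta_\nu\|_{L^2(M)},
\]
so $\beta_\nu\to0$ in $L^2(M)$. In a fixed collar of $X$, the complex structures and all the metrics converge smoothly. Therefore the local subelliptic estimates
\[
\|\eta\beta_\nu\|_{s+1}\leq C_s\big(\|\eta'\alpha_\nu\|_s+\|\eta'\beta_\nu\|_0\big),
\]
for nested cutoffs $\eta,\eta'$ in that collar, hold uniformly in $\nu$ \cite{FK,GK}. Hence $v_\nu\to0$ smoothly near $X$.
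\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The CR structures induced on $X_p$ by $\iota_\nu$ are embeddable and converge to the original one. After passing to a subsequence they have a limit algebra $A_p$, of codimension at most $h_p$ by Proposition~\ref{finite}. We claim that
\begin{equation}\label{local}
A=\{f\in\cO:\ f|_{X_p}\in A_p\text{ for all }p\in P\}.
\end{equation}
The inclusion $\subset$ follows from Lemma~\ref{conv}(a).

Conversely, let $f$ belong to the right side. There are holomorphic functions $f_{\nu,p}$ on $D_{\nu,p}(\varepsilon)$, smooth up to the boundary, whose boundary values tend to $f|_{X_p}$. By Lemma~\ref{conv}(a) they tend to $f$ locally smoothly on $\ol D_p\setminus\{p\}$. Let $\eta_p\in C_c^\infty(D_p)$ equal $1$ on $D_p(\varepsilon/2)$. Using \eqref{dec}, define on $\ol V_\nu$
\[
u_\nu=\sum_p\eta_pf_{\nu,p}+\Big(1-\sum_p\eta_p\Big)f\circ\iota_\nu^{-1}.
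\]
Proposition~\ref{solve} applies to $\alpha_\nu=\db u_\nu$. Then $(u_\nu-v_\nu)|_X$ lies in $\cO_\nu$ and tends to $f$. This proves \eqref{local}, and with it $\operatorname{codim}A\leq h(X)$.

It remains to show that $f|_{X_p}\in A_p$ when $f-f(p)\in\mm_p^{2h_p}$. This is clear if $h_p=0$. Otherwise let $R$ be the algebra of functions holomorphic near $\ol D_p$, and let $\mathfrak n\subset R$ be the ideal of $p$. By Cartan's Theorem B, elements of $R$ extend holomorphically to an ambient ball. Hence polynomials in $\Phi$ are dense in $R$, and the functions $\Phi_j-\Phi_j(p)$ generate $\mathfrak n$. The same theorem shows that an element of $R$ whose germ lies in $\mm_p^k$ belongs to $\mathfrak n^k$.

Since $A_p$ is closed, \eqref{gj} gives $g_jR\subset A_p$. Let $\lambda$ be a functional on $R$ vanishing on $A_p\cap R$. Then $g_j\in\mathfrak a_\lambda$. By the choice of $\varepsilon$, $g_j$ is a power of $\Phi_j-\Phi_j(p)$ times a unit of $R$. Thus $\mathfrak n$ is nilpotent in $R/\mathfrak a_\lambda$. That algebra has dimension at most $2h_p$ by Lemma~\ref{rank}, so $\mathfrak n^{2h_p}\subset\mathfrak a_\lambda\subset\ker\lambda$. As $\lambda$ was arbitrary, $\C+\mathfrak n^{2h_p}\subset A_p$.

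By \eqref{local}, a function as in the theorem lies in every limit algebra, and so is stable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exists}]
By Cartan's Theorem A there are finitely many holomorphic functions $u_j$ on $V^+$ that lie in $\mm_p^{2h_p}$ for all $p\in V$ and have no common zero on $X$. The map $(u_j,u_j\Phi_k)_{j,k}$ embeds $X$, and it is stable by Theorem~\ref{main}.
\end{proof}

\section{Rational singularities, circle actions and sharpness}\label{s:app}

\subsection{Dimension three}
We use the theorem of Bogomolov and de Oliveira \cite{BO}: a relatively compact strictly pseudoconvex surface without $(-1)$-curves has arbitrarily small deformations that are Stein.

\begin{proof}[Proof of Theorem~\ref{three}]
If $V$ has at most rational singularities, then $h(X)=0$ and Theorem~\ref{main} applies.

Conversely, suppose that every embedding is stable. Then every $f\in\cO$ is stable, because $(\Phi,f)$ is an embedding. Let $Y$ be the minimal resolution of $\ol V$. Applying \cite{BO} to a slightly larger surface, we obtain complex structures $I_\nu\to I$ on $Y$ whose interiors $Y_\nu$ are Stein. By stability and Lemma~\ref{conv}(a), every $f\in\cO$ is a limit in $C^\infty(Y)$ of $I_\nu$-holomorphic functions.

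Fix $p\in V$ and choose $z\in\cO^2$ with $z(p)=0\notin z(X)$. Normal surfaces are Cohen--Macaulay. So near a small closed ball $\ol B$ about $0$, the sheaf $z_*\cO_V$ is free, with a basis $e_1,\dots,e_d\in\cO$. We may assume that no singular point lies over $\partial B$. Take holomorphic approximations $z_\nu$ and $e_{\nu,i}$ on $Y_\nu$. Then $z_{\nu*}\cO_{Y_\nu}$ is locally free of rank $d$ near $\ol B$.

For large $\nu$, the $e_{\nu,i}$ form a basis at each point of $\partial B$. If not, there are points $\zeta_\nu\in\partial B$ and unit vectors $c_\nu\in\C^d$ with $\sum_ic_{\nu,i}e_{\nu,i}$ in the ideal sheaf generated by $z_\nu-\zeta_\nu$. By local duality, membership in this ideal is equivalent to the vanishing of Grothendieck residues. Sums of these residues are integrals over fixed small spheres around the points of the limit fibre, so they pass to the limit. We would obtain a nontrivial relation among the $e_i$ in that fibre, which is impossible.

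The zero divisor of $e_{\nu,1}\wedge\dots\wedge e_{\nu,d}$ in $B$ is therefore compact, hence empty. So the $e_{\nu,i}$ form a basis over $B$. Put $T_\nu=(\operatorname{Tr}(e_{\nu,i}e_{\nu,j}))$. By duality for finite maps, the forms
\[
\theta_{\nu,i}=\sum_j(T_\nu^{-1})_{ij}(z_\nu)\,e_{\nu,j}\,dz_{\nu,1}\wedge dz_{\nu,2}
\]
are holomorphic on $z_\nu^{-1}(B)\subset Y_\nu$. The corresponding forms $\theta_i$ on $V$ generate the dualizing sheaf $\omega_V$ near $p$. By Lemma~\ref{conv}(c), $T_\nu$ converges to the corresponding matrix $T$, and $\det T\not\equiv0$. By Lemma~\ref{conv}(b), the $\theta_i$ are holomorphic on $Y$ across the exceptional set. Laufer's formula $h_p=\dim(\omega_V/\pi_*K_Y)_p$ \cite{La} now gives $h_p=0$.
\end{proof}

\subsection{Circle actions}

\begin{proof}[Proof of Theorem~\ref{circle}]
The action extends to $V$ and fixes each of the finitely many singular points. CR functions of nonzero weight vanish at every fixed point, and those of weight zero are constant. Since finite Fourier sums are dense in $\cO$, there is at most one fixed point. This justifies the definition of $m_0$.

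If $h(X)=0$, all CR functions are stable. Otherwise, note that the weights on $\mm_o^k/\mm_o^{k+1}$ have absolute value at most $kw$. So a function of weight $m>(2h(X)-1)w$ lies in $\mm_o^{2h(X)}$, and it is stable by Theorem~\ref{main}.

Invariant deformations are embeddable. For these, replace an approximation $f_\nu$ of $f\in H^0_{b,m}(X)$ by $\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}f_\nu(e^{i\theta}x)\,d\theta$.
\end{proof}

\subsection{Sharpness}
Like those of \cite{CL}, our examples are circle bundles. We deform a vector bundle into an affine bundle, and the obstruction is a Weierstrass gap.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $C$ be a curve of genus $g$ with a holomorphic $1$-form $\alpha$ vanishing to order $2g-2$ at a point $x$. One may take an elliptic curve if $g=1$, and a Weierstrass point of a hyperelliptic curve otherwise. Let $L$ be a positively curved line bundle on $C$ of degree at least $2g+1$. Let $Y$ be the closed unit ball bundle of $E=(L^{-1})^{\oplus(n-1)}$.

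The boundary $X$ of $Y$ is strictly pseudoconvex, and scalar multiplication is a free transversal CR action on it. The filling is obtained by contracting the zero section to a point $o$. The algebra $\bigoplus_mH^0(C,\operatorname{Sym}^mE^*)$ is generated in degree one \cite{Mu}, so $w=1$. Also,
\[
h(X)=\sum_{m\geq0}\dim H^1(C,\operatorname{Sym}^mE^*)=g.
\]

Let $\xi$ be a coordinate on a disc $U$ centred at $x$, and let $y_1,\dots,y_{n-1}$ be fibre coordinates over $U$. Let $\eta\in C_c^\infty(U)$ be a cutoff equal to $1$ near $x$. For $t>0$, define a complex structure $I_t$ on $E$ that is unchanged outside $E|_U$ and has holomorphic coordinates
\[
\xi,\quad y_1+t(1-\eta)/\xi,\quad y_2,\dots,y_{n-1}
\]
over $U$. Then $I_t\to I$ on $Y$ as $t\to0$, and the induced CR structures on $X$ are embeddable. The section of $E$ over $C\setminus\{x\}$ that equals $(t\eta/\xi,0,\dots,0)$ over $U$, and zero elsewhere, is $I_t$-holomorphic. For a fixed small $r>0$, it maps $C\setminus\{|\xi|<t/r\}$ into the interior of $Y$.

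Suppose that $f$ is stable. By Lemma~\ref{conv}(a), along a sequence $t\to0$ it is a limit in $C^\infty(Y)$ of $I_t$-holomorphic functions $f_t$. Write $\alpha=\xi^{2g-2}u(\xi)\,d\xi$ with $u(0)\neq0$. Stokes' theorem on $C\setminus\{|\xi|<t/r\}$ gives
\[
\int_{|\xi|=t/r}f_t(\xi,t/\xi,0,\dots,0)\,\xi^{2g-2}u(\xi)\,d\xi=0.
\]
Substitute $\xi=t/y$, divide by $t^{2g-1}$ and let $t\to0$. This yields
\[
\int_{|y|=r}f(0,y,0,\dots,0)\,y^{-2g}\,dy=0.
\]
Now choose $s\in H^0(C,E^*)$ restricting to $y_1$ on the fibre over $x$. The function $f=s^{2g-1}$ has weight $2g-1$ and lies in $\mm_o^{2g-1}$. For it the last integral equals $2\pi i$, so $f$ is unstable.
\end{proof}

Adjoining this $f$ to an equivariant embedding of higher weights gives an unstable equivariant embedding whose smallest weight is exactly $m_0$. In these examples the Fourier components $H^1_{b,m}(X)$ vanish for all $m\geq1$. So the vanishing of those groups, which governs invariant deformations in \cite{HLM}, does not control general ones.

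\begin{thebibliography}{99}
\bibitem{BG} R. Beals, P. Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Studies 119, 1988.
\bibitem{BO} F. Bogomolov, B. de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. 207 (1997).
\bibitem{BdM} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'em. Goulaouic--Lions--Schwartz 1974--75, Exp. 9.
\bibitem{BE} D. Burns, C. Epstein, \emph{Embeddability for three-dimensional CR-manifolds}, J. Amer. Math. Soc. 3 (1990).
\bibitem{CL} D. Catlin, L. Lempert, \emph{A note on the instability of embeddings of Cauchy--Riemann manifolds}, J. Geom. Anal. 2 (1992).
\bibitem{Ep92} C. Epstein, \emph{CR-structures on three dimensional circle bundles}, Invent. Math. 109 (1992).
\bibitem{Ep08} C. Epstein, \emph{Subelliptic $\mathrm{Spin}_\C$ Dirac operators, III}, Ann. of Math. 168 (2008).
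\bibitem{Ep12} C. Epstein, \emph{Addendum to: Subelliptic $\mathrm{Spin}_\C$ Dirac operators, III}, Ann. of Math. 176 (2012); arXiv:1203.5456.
\bibitem{EH} C. Epstein, G. Henkin, \emph{Stability of embeddings for pseudoconcave surfaces and their boundaries}, Acta Math. 185 (2000).
\bibitem{FK} G. Folland, J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies 75, 1972.
\bibitem{GK} R. Greene, S. Krantz, \emph{Deformation of complex structures, estimates for the $\db$ equation, and stability of the Bergman kernel}, Adv. Math. 43 (1982).
\bibitem{HL} F. R. Harvey, H. B. Lawson, \emph{On boundaries of complex analytic varieties, I}, Ann. of Math. 102 (1975).
\bibitem{HLM} C.-Y. Hsiao, X. Li, G. Marinescu, \emph{On the stability of equivariant embedding of compact CR manifolds with circle action}, arXiv:1608.00893.
\bibitem{HLY} X. Huang, H.-S. Luk, S. S.-T. Yau, \emph{On a CR family of compact strongly pseudoconvex CR manifolds}, J. Differential Geom. 72 (2006).
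\bibitem{La} H. Laufer, \emph{On rational singularities}, Amer. J. Math. 94 (1972).
\bibitem{Le92} L. Lempert, \emph{On three-dimensional Cauchy--Riemann manifolds}, J. Amer. Math. Soc. 5 (1992).
\bibitem{Le94} L. Lempert, \emph{Embeddings of three dimensional Cauchy--Riemann manifolds}, Math. Ann. 300 (1994).
\bibitem{Le95} L. Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. 121 (1995).
\bibitem{LS} X. Li, G. Su, \emph{On a holomorphic family of Stein manifolds with strongly pseudoconvex boundaries}, J. Geom. Anal. 30 (2020); arXiv:1902.07365.
\bibitem{Mu} D. Mumford, \emph{Varieties defined by quadratic equations}, in: Questions on Algebraic Varieties, C.I.M.E., 1970.
\bibitem{Ta} N. Tanaka, \emph{A differential geometric study on strongly pseudo-convex manifolds}, Kinokuniya, 1975.
\bibitem{Ya} S. S.-T. Yau, \emph{Kohn--Rossi cohomology and its application to the complex Plateau problem, I}, Ann. of Math. 113 (1981).
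\end{thebibliography}
\end{document}
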